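\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\ord}{\mathrm{ord}}

\title{Hilbert Irreducibility and Complex Multiplication\\ on Compact Shimura Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

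\begin{document}
\maketitle

\section*{Introduction}

This paper proves Hilbert's irreducibility theorem at the CM points of a compact Shimura curve over any totally real field. By a theorem of Shimura \cite{Sh}, a point with complex multiplication by $K$ lifts to a $K^\ab$-rational point of every congruence cover. We show that any other cover, ramified or not, has only finitely many such points. If the cover has no nontrivial congruence subcover, its fiber is irreducible over $K^\ab$ at all but finitely many CM points (theorem \ref{thm:main}). The field $K$ and the conductor vary freely, and no Riemann hypothesis is assumed.

Dvornicich and Zannier \cite{DZ} proved the analogous theorem for covers of a torus, with roots of unity in place of CM points. Zannier \cite{Za} posed the problem for torsion points of abelian varieties. I know of no earlier result for general covers of a compact Shimura curve. The nearest work concerns Heegner points, whose divisibility is a question about certain abelian covers. Cornut \cite{Co} treated them for fixed $K$ by combining equidistribution in the supersingular locus with a theorem of Ihara \cite{Ih}; see \cite{CV} for Shimura curves. Burungale and Tian \cite{BT} proved nonvanishing in characteristic zero as $K$ varies over a totally real field, and raised the question of nonvanishing modulo a prime. Our theorem gives the indivisibility of the Heegner points themselves in that setting (corollary \ref{cor:heegner}), and also a case of the Zilber--Pink conjecture (corollary \ref{cor:ZP}).

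The proof has three steps. We first show that a noncongruence cover has many independent Hecke translates (theorem \ref{thm:fixed}). There are no cusps, so $q$-expansions are unavailable, and we adapt instead an argument of Prasad and Rapinchuk \cite{PR2,Ra}. Next suppose that a few fixed primes split in $K$. As in Edixhoven's work \cite{Ed}, Frobenius then acts on the CM point by a Hecke correspondence. An abelian point of the cover satisfies so many congruences that its height must be impossibly large (theorem \ref{thm:split}). Height bounds from such congruences go back to Dobrowolski \cite{Do} and Amoroso--Dvornicich \cite{AD}, and amplification by Hecke translates was used for another purpose by Calegari, Dimitrov and Tang \cite{CDT}. Finally, the split case itself produces primes at which the supersingular points obstruct abelian lifts, and these primes dispose of all remaining $K$. The result is ineffective, since the Brauer--Siegel theorem is used.

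\section{Shimura Curves and CM Points}

Fix a totally real number field $F\subset\Qb\subset\mathbb{C}$ and a quaternion division algebra $B$ over $F$, split at the given real place and ramified at the others. A subscript $f$ denotes finite adelic points, and $\fh$ is the upper half plane. For a compact open $U\subset B_f^\times$, the Shimura curve $X_U$ is a smooth projective curve over $F$ with
\[
X_U(\mathbb{C})=B^\times\backslash\,\fh^\pm\times B_f^\times/U .
\]
Fix a maximal order, and let $U(\fm)$ be its principal congruence subgroup of level $\fm\subset\cO_F$. The geometric components of $X_{U(\fm)}$ are indexed, through the reduced norm, by the narrow ray class group modulo $\fm$. They are defined over the corresponding class field $F_\fm$. Let $X(\fm)$ be the component consisting of the points $[z,1]$, $z\in\fh$, and put
\[
\M=\bigcup_\fm\Qb(X(\fm)).
\]

Let $G$ be the group of elements of $B$ of reduced norm one. By Chevalley's theorem on units, $\M$ is the field of automorphic functions over $\Qb$ for the congruence subgroups of $G(F)$. For $g\in G_f$ with $g^{-1}U(\fm')g\subset U(\fm)$, the formula $[z,\beta]\mapsto[z,\beta g]$ defines a morphism $p_g:X(\fm')\to X(\fm)$. These morphisms give an action of $G_f$ on $\M$.

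After a Hecke translation, any component of any $X_U$ is a quotient of some $X(\fm)$. We may thus regard its function field as a subfield of $\M$, over which $\M$ is Galois. If $Y$ is a geometrically irreducible curve and $\pi:Y\to X_U$ is nonconstant, we put
\[
d(\pi)=[\M\cdot\Qb(Y):\M].
\]
This is the degree of $Y$ over its largest congruence subcover. In particular $d(\pi)=1$ exactly when $Y$ is a \textit{congruence cover}.

A point $x=[z,1]$ of $X(\fm)$ is a \textit{CM point with field $K$} if $z$ is fixed by $K^\times$, for a totally imaginary quadratic extension $K\subset B$ of $F$. We set
\[
I(x)=[\hat\cO_K^\times:K_f^\times\cap U(\fm)],\qquad D(x)=|\mathrm{disc}\,K|\cdot I(x).
\]
The index $I(x)$ is a product of local indices $I_v(x)$ over the primes $v$ of $F$.

We need the following facts. We always take $\fm$ sufficiently divisible. In \textbf{S2} and \textbf{S3}, $v$ is a prime of $F$ outside a finite set depending on $\fm$, and points are reduced on the smooth model at a fixed place of $\Qb$ above $v$.

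\begin{description}
\item[S1] A CM point $[z,\beta]$ is rational over $K^\ab$. With a suitable normalization of the reciprocity map, $t\in K_f^\times$ acts by $t\cdot[z,\beta]=[z,t\beta]$.
\item[S2] If $v$ splits in $K$ and $t\cdot x$ has the same reduction as $x$, then $t\cdot x\in\cO_{K,v}^\times\cdot x$.
\item[S3] The supersingular points of $X_{U(\fm)}$ form a set $B'^\times\backslash B_f'^\times/U'$, with $B'$ a totally definite quaternion algebra. Those on one geometric component form a fiber of the reduced norm. If $v$ does not split in $K$, there are an embedding $K\to B'$ and an element $\beta'$ such that $t\cdot x$ reduces to the supersingular point $[t\beta']$ for all $t\in K_f^\times$.
\item[S4] A Weil height on $X(\fm)$ satisfies $h(x)\ll_\epsilon D(x)^\epsilon$ at CM points, for every $\epsilon>0$.
\end{description}

For \textbf{S1} see \cite{Sh}. For \textbf{S2} and \textbf{S3}, which rest on Carayol's models \cite{Ca}, see \cite[\S3]{CV}, \cite[\S5]{Zh} and \cite[Ch.~8]{YZZ}. The bound \textbf{S4} follows from the averaged Colmez formula as in \cite{Ts}, and is proved for all Shimura varieties in \cite{PST}.

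The index of $\cO_K^\times\cap U(\fm)$ in $\cO_K^\times$ and the regulator of $K$ are bounded independently of $K$. The Brauer--Siegel theorem therefore gives
\begin{equation}\label{eq:orbit}
\#(K_f^\times\cdot x)\gg|\mathrm{disc}\,K|^{1/3}I(x)\ge D(x)^{1/3}.
\end{equation}
CM points with $D(x)$ bounded have bounded degree and height, so they are finite in number.

It is convenient to normalize the covers. A \textit{standard cover} consists of a curve $X=X(\fm)$, a Galois cover $Z\to X$ of smooth projective connected curves over $\Qb$ with group $N$, and a finite Galois extension $k$ of $F$. We require that $Z\to X$ and the action of $N$ be defined over $k$, and that
\begin{equation}\label{eq:standard}
\Qb(Z)\cap\M=\Qb(X),\qquad k\cap F^\ab=F_\fm .
\end{equation}
Then $\Omega=\M\cdot\Qb(Z)$ is Galois over $\M$ with group $N$. Every Galois cover becomes standard after a base change. Indeed, raise the level and take a component to get the first equality, and choose a field of definition $k$. Then raise the level again until $F_\fm\supset k\cap F^\ab$, and replace $k$ by $kF_\fm$. In particular every finite Galois extension $\Omega$ of $\M$ comes from a standard cover, with $k$ as large as we please.

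Given a standard cover, write $A_K=kK^\ab$; this is an abelian extension of $kK$. Let $x\in X$ be a CM point that is not a branch point. The fiber of $Z$ at $x$ generates a Galois extension $A_x$ of $A_K$, whose group $N_x$ is a subgroup of $N$, defined up to conjugacy. Our goal is to prove that $N_x=N$ for all but finitely many $x$. If $N_x$ lies in a subgroup $N'$, then $Z/N'$ has an $A_K$-rational point above $x$.

A prime $\fp$ of $k$ will be called \textit{usable} if $k_\fp=\Q_p$ and $\fp$ lies outside a finite set depending only on the cover. This set contains the primes dividing $2\fm$ or the discriminant of $B$, those excluded in \textbf{S2} and \textbf{S3}, and those where the cover or one of its subcovers has bad reduction. It will be enlarged once more in section \ref{sec:split}. We use the same letter for the prime of $F$ below $\fp$, so that $G(F_\fp)=\SL_2(\Q_p)$. Since $\fp$ splits in $F_\fm$, we have $F_\fp^\times\subset F^\times U(\fm)$, and the central subgroup $F_\fp^\times$ acts trivially on $X_{U(\fm)}$.

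\section{Hecke Translates}

Each element of $G_f$ extends to an automorphism of an algebraic closure $\overline\M$. Hence $G_f$ acts on the set of finite Galois extensions of $\M$, and on $\mathrm{Hom}(\Gal(\overline\M/\M),\F_\ell)$ for each prime $\ell$. The stabilizers are open, since every such extension comes from a standard cover. We call a Galois extension \textit{simple} if its group is a finite simple group, possibly cyclic. Recall that an open noncompact subgroup of $\SL_2(F_v)$ is the whole group.

Let $\hat G$ be the completion of $G(F)$ with respect to all its arithmetic subgroups. By strong approximation there is an exact sequence
\[
1\to\cC\to\hat G\xrightarrow{\ \varrho\ }G_f\to1 .
\]
The congruence kernel $\cC$ is the Galois group over $\M$ of the field of automorphic functions for all arithmetic subgroups. On its quotients, the action of $G_f$ just defined is induced by conjugation in $\hat G$.

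We use two theorems about this sequence. Margulis \cite{Ma} proved that every noncentral normal subgroup of $G(F)$ is open in the topology induced from $G_f$; its closure in $\hat G$ therefore contains $\cC$. Prasad and Rapinchuk \cite{PR1} proved that a topological central extension of $G_f$ by $\R/\Z$ that splits over $G(F)$ is trivial; their theorem applies because $\SL_2(\R)$ is not simply connected. Together these show that
\begin{equation}\label{eq:invariants}
\mathrm{Hom}(\cC,\F_\ell)^{G_f}=0 .
\end{equation}
Indeed, an invariant character extends to a continuous character $\hat G\to\R/\Z$ by the second theorem, and this extension kills $\cC$ by the first.

Step (c) in the next proof is the centralizer argument of \cite{PR2}, which is applied to sets of positive density in \cite{Ra}. We give it in full because we need upper density.

\begin{thm}\label{thm:fixed}
Let $\Omega$ be a simple extension of $\M$. The set $S$ of primes $v$ of $F$, unramified in $B$, such that $G(F_v)$ fixes $\Omega$ has Dirichlet density zero.
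\end{thm}

\begin{proof}
The branch points of $\Omega$ form a closed discrete subset of $\fh$. If $S$ is nonempty, strong approximation shows that the stabilizer of $\Omega$ in $G(F)$ is dense in $\SL_2(\R)$, so there are no branch points. We may thus assume that $\Omega$ corresponds to an open normal subgroup $E\subset\cC$ with simple quotient.

Let $S_0$ be the set of all primes unramified in $B$. For $\Sigma\subset S_0$, let $G_\Sigma\subset G_f$ be the restricted product of the $G(F_v)$, $v\in\Sigma$. It has no nontrivial continuous homomorphism to a finite group. Call an open normal subgroup $E\subset\cC$ \textit{$\Sigma$-split} if there is an open subgroup $W\subset\hat G$, normalized by $\cC$, with
\[
W\cap\cC=E,\qquad \varrho(W)\supset G_\Sigma .
\]

(a) \textit{If $G_\Sigma$ fixes some $E$ with simple quotient, then some $E'$ with simple quotient is $\Sigma$-split.} If $\cC/E$ is nonabelian, let $W$ be the group of elements that normalize $E$ and act trivially on $\cC/E$. It is open and meets $\cC$ in $E$. Its image contains $G_\Sigma$, since $G_\Sigma\to\mathrm{Out}(\cC/E)$ is trivial.

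Otherwise $E$ is the kernel of a nonzero $f:\cC\to\F_\ell$ fixed by $G_\Sigma$. By \eqref{eq:invariants} there is $g\in G_f$ with $f'=f-gf\ne0$, and we may take $g$ trivial at $\Sigma$. Conjugation by a lift of $g$ identifies the central extensions of $G_\Sigma$ defined by $f$ and $gf$. Hence the central extension defined by $f'$ splits over $G_\Sigma$. It also splits over a small compact open subgroup of the factor of $G_f$ away from $\Sigma$. The two splittings commute, since $G_\Sigma$ has no character of order $\ell$. The inverse image of their product is a group $W$ for $E'=\ker f'$.

(b) \textit{No $E\neq\cC$ is $S_0$-split.} The group $W$ would have finite index in $\hat G$, and so would contain $\cC$ by the theorem of Margulis.

(c) \textit{If $\Sigma$ has upper density $\delta>0$, every $\Sigma$-split $E$ is fixed by $G_{S_0}$.} Call a quadratic extension $K/F$ exceptional if the primes of $K$ above $\Sigma$ have upper density less than $\delta/2$. Suppose $\chi_1,\dots,\chi_m$ are the characters of distinct exceptional fields. Along a sequence $s\to1$ realizing $\delta$, the quotient
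\[
\sum_{v\in\Sigma}(\chi_1+\dots+\chi_m)(v)\,Nv^{-s}\Big/\log\frac1{s-1}
\]
is at most $-m\delta/2+o(1)$. By Cauchy--Schwarz and orthogonality, its absolute value is at most $\sqrt m+o(1)$. Thus there are only finitely many exceptional fields.

If $K$ is not exceptional, class field theory shows that the closure of $K^\times K_\Sigma^\times$ has index at most $2/\delta$ in $K_f^\times$. Let $T$ be the norm one torus of $K$ and put $n=\lfloor2/\delta\rfloor!$. Applying $t\mapsto t/\bar t$, we find that
\begin{equation}\label{eq:approx}
T(F_v)^n\subset\overline{T(F)\,T_\Sigma}\quad\text{in $T_f$, for every $v$.}
\end{equation}

Now fix $v\in S_0\setminus\Sigma$, with uniformizer $\varpi$. Let $\tilde a\in\hat G$ lift $a=\mathrm{diag}(\varpi^n,\varpi^{-n})\in G(F_v)$, and put $W'=\tilde aW\tilde a^{-1}$. For each exceptional field choose a prime in $S_0\setminus\{v\}$ that is inert in it. Let $\mathcal U$ be the set of $h\in\varrho(W\cap W')$ with the following two properties. At each chosen prime, $h$ has distinct eigenvalues in the local field. At $v$, we have $h_v=\kappa d\kappa^{-1}$ with $d\ne\pm1$ diagonal and $\kappa\in G(F_v)\cap\varrho(W\cap W')$. The set $\mathcal U$ is open and nonempty.

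Suppose $t\in G(F)\cap W$ has image in $\mathcal U$. Then $K=F(t)$ is not exceptional, and $\kappa a\kappa^{-1}\in T(F_v)^n$. By \eqref{eq:approx} there is $t'\in T(F)$ with $\varrho(t')\in\kappa a\kappa^{-1}\varrho(W)$. Since $\kappa$ lifts to $W\cap W'$ and $\cC$ normalizes $W$, we get $t'Wt'^{-1}=W'$. But $t'$ commutes with $t$, so $t\in W'$.

As $G(F)$ is dense in $\hat G$, it follows that $W\cap\varrho^{-1}(\mathcal U)\subset W'$. The left side contains a coset $Ew$ with $w\in W\cap W'$. Therefore $E\subset W'\cap\cC=\tilde aE\tilde a^{-1}$, and equality holds because the indices agree. The stabilizer of $E$ in $G(F_v)$ is open and contains $a$, so it is $G(F_v)$. This proves (c), the primes of $\Sigma$ being clear.

If $S$ had positive upper density, then (a) for $S$, followed by (c) and by (a) for $S_0$, would contradict (b).
\end{proof}

Let $\Omega$ be any finite Galois extension of $\M$, and let $\fq$ be a prime with $G(F_\fq)=\SL_2(\Q_q)$. We say that $\fq$ is \textit{free for $\Omega$} if $\SL_2(\Z_q)$ fixes $\Omega$ and $\SL_2(\Q_q)$ fixes no simple subextension of $\Omega$. By theorem \ref{thm:fixed}, the primes that are not free have density zero. Let $o$ be the standard vertex of the tree of $\SL_2(\Q_q)$, and write $\|g\|$ for the distance from $o$ to $go$.

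\begin{lemma}\label{lem:independent}
If $\fq$ is free for $\Omega$, there is an integer $b\ge1$ with the following property. Suppose that $g_1,\dots,g_n\in\SL_2(\Q_q)$, that the $\|g_i\|$ differ pairwise by at least $2b$, and that some edge at $o$ lies on none of the segments $[o,g_io]$. Then $g_1\Omega,\dots,g_n\Omega$ are linearly disjoint over $\M$.
\end{lemma}

\begin{proof}
Let $\omega$ be a simple subextension of $\Omega$, or a nonzero homomorphism from $\Gal(\Omega/\M)$ to some $\F_\ell$. There are finitely many such objects, and $\SL_2(\Z_q)$ permutes them. The stabilizer of $\omega$ in the upper unipotent group $\Q_q$ is open and proper, so it equals $q^{c(\omega)}\Z_q$ for an integer $c(\omega)$. Choose $b$ so that $2b$ exceeds all differences of these integers.

Multiplying all the $g_i$ on the left by one element of $\SL_2(\Z_q)$, we may assume that the omitted edge points toward the end fixed by the upper triangular group. Then
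\[
g_i=u_i\,\mathrm{diag}(q^{a_i},q^{-a_i})\,\kappa_i,
\]
with $u_i$ upper unipotent, $\kappa_i\in\SL_2(\Z_q)$ and $2a_i=\|g_i\|$. Hence $c(g_i\omega)=c(\kappa_i\omega)+\|g_i\|$. In particular $c(g_i\omega)\ne c(g_j\omega')$ whenever $i\ne j$.

By induction, the compositum of $g_2\Omega,\dots,g_n\Omega$ has the direct product as its Galois group. If it met $g_1\Omega$ nontrivially, the intersection would contain a simple extension. A nonabelian simple quotient of a direct product factors through one factor. That would give $g_1\omega=g_j\omega'$ with $j>1$, which is impossible. A cyclic quotient would give a nontrivial relation $\sum g_if_i=0$ among characters. This is also impossible: the nonzero term with the largest $c$ is moved by a unipotent element that fixes all the others.
\end{proof}

\section{Split Primes}\label{sec:split}

Fix a standard cover, with associated extension $\Omega$. Choose a nonconstant $\xi\in k(X)$. For each proper subgroup $N'\subset N$, with $Y=Z/N'$, choose a generator $\theta$ of $k(Y)$ over $k(\xi)$ that is integral over $\cO_k[\xi]$. By \eqref{eq:standard}, $\theta\notin\M$. Let $P\in\cO_k[T_1,T_2]$ be its minimal polynomial, monic in $T_2$. The discriminant $\delta(T_1)\ne0$ can be written
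\[
\delta=P_1P+P_2\,\partial P/\partial T_2,\qquad P_1,P_2\in\cO_k[T_1,T_2].
\]
We remove from the usable primes those at which $\xi$, or one of the $\delta(\xi)$, does not reduce to a nonzero rational function.

The next lemma is an explicit form of the overconvergence of Frobenius on an \'etale cover, familiar from the work of Dwork and Monsky--Washnitzer. We normalize $\ord\,p=1$.

\begin{lemma}\label{lem:hensel}
Let $\fp$ be usable, let $Q\ge1$ be a power of $p$, and let $0<\epsilon\le1$. There are polynomials $\Phi_m$ over $\cO_k$, of degree $O(m)$, with the following property. Suppose $u,v,u',v'$ are integers of $\overline{k_\fp}$ such that $\delta(u)$ is a unit and
\[
P(u,v)=P(u',v')=0,\qquad\ord(u'-u^Q)\ge\epsilon,\qquad\ord(v'-v^Q)>0 .
\]
Then $\ord\big(v'-\Phi_m(u,u',v,\delta(u)^{-1})\big)\ge m\epsilon$ for all $m\ge1$.
\end{lemma}

\begin{proof}
Put $\eta=v'-v^Q$, and multiply the equation $P(u',v^Q+\eta)=0$ by $(P_2(u,v)/\delta(u))^Q$. It takes the form
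\[
\eta=\alpha_0+\alpha_1\eta+\dots+\alpha_d\eta^d,
\]
where the $\alpha_i$ are fixed polynomials in $u,u',v,\delta(u)^{-1}$. Since $k_\fp=\Q_p$, every polynomial $H$ over $\cO_k$ satisfies $H(u^Q,v^Q)\equiv H(u,v)^Q \pmod p$. It follows that $\alpha_0$ and $\alpha_1$ have valuation at least $\epsilon$.

The equation has a unique solution of positive valuation. It is the sum, over rooted planar trees, of the monomials in which a vertex with $i$ children contributes $\alpha_i$. A tree with fewer than $m$ vertices of type $0$ or $1$ has fewer than $2m$ vertices in all. Every other tree contributes a term of valuation at least $m\epsilon$, so truncating the sum gives $\Phi_m$.
\end{proof}

Let $\fp_1,\fp_2,\fq$ be usable primes with distinct residue characteristics. Suppose that $\fp_1$ and $\fp_2$ are free for $\Omega$, and let $b$ be an integer that serves for both in lemma \ref{lem:independent}. Let $\Omega_1$ be the compositum of the finitely many fields $g\Omega$ with $g\in G(F_{\fp_1})\cup G(F_{\fp_2})$ and $\|g\|\le4b$. We call the triple \textit{adapted} if $\fq$ is free for $\Omega_1$. By theorem \ref{thm:fixed}, every set of primes of $k$ of positive density contains an adapted triple.

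\begin{thm}\label{thm:split}
Fix an adapted triple. Then $N_x=N$ for all but finitely many CM points $x\in X$ whose field is split at $\fp_1$, $\fp_2$ and $\fq$.
\end{thm}

\begin{proof}
Let $x=[z,1]$ be such a point, with $D=D(x)$ large. Suppose that $y\in Y(A_K)$ lies above $x$, where $Y=Z/N'$ and $N'\ne N$. The letter $C$ denotes positive constants that depend only on the cover, the functions chosen above and the triple. Put
\[
n=\lfloor\lambda\log D\rfloor,
\]
where $\lambda>0$ is a small constant fixed below. Let $\fp$ be one of $\fp_1,\fp_2$ for which $I_\fp(x)\le I(x)^{1/2}$.

\medskip
\textit{Step 1: the Galois elements.} Choose a prime $\fp'$ of $kK$ above $\fp$. Its completion is $\Q_p$. Let $a\mapsto[a]\in\Gal(A_K/kK)$ be the local Artin map, with $[p]$ an arithmetic Frobenius. Write $K_\fp=\Q_p\times\Q_p$. Since $F_\fp^\times$ acts trivially, \textbf{S1} shows that
\[
[\beta^2]x=[z,s],\qquad s=(\beta,\beta^{-1})^{\pm1}\in G(F_\fp).
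\]
The order $K_\fp\cap M_2(\Z_p)$ consists of the pairs of integers congruent modulo $p^e$, for some $e\ge0$. The number $\|s\|$ is the valuation of the determinant of a multiple of $s$ that is primitive in this order. Hence
\begin{equation}\label{eq:distance}
\|s\|=\begin{cases}2i&\text{if $\ord(\beta-1)=e-i$ and $0<i<e$,}\\
2e+2i&\text{if $\beta=p^i$ and $i>0$.}\end{cases}
\end{equation}

If $e>b$, take $\beta$ with $\ord(\beta-1)=e-b$ and put $Q=1$. If $e\le b$, take $\beta=p^b$ and put $Q=p^{2b}$. Set $\sigma=[\beta^2]$. In both cases $2b\le\|s\|\le4b$. Since $A_K/kK$ is abelian, $\sigma$ preserves every place $\fP$ of $A_K$ above $\fp'$, and induces the $Q$th power map on its residue field.

Let $u$ be the value of $\xi$ at a conjugate of $x$ over $kK$. If $u$ is $\fP$-integral, we claim that
\begin{equation}\label{eq:congruence}
\ord_\fP(\sigma u-u^Q)\ge\epsilon:=p^{-b}.
\end{equation}
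Indeed, $u$ is fixed by $[a]$ for every unit $a\equiv1\pmod{p^e}$, so it lies in $\Z_p^{\mathrm{ur}}[\mu_{p^e}]$. If $e\le b$, this ring has ramification index at most $p^b$. If $e>b$, then $\sigma$ fixes $\Z_p^{\mathrm{ur}}$ and multiplies each element of $\mu_{p^e}$ by an element of $\mu_{p^b}$. Either way \eqref{eq:congruence} follows.

Now make the same construction at $\fq$. Let $e'$ be the exponent there, and let $b'$ be the constant of lemma \ref{lem:independent} for $\Omega_1$. Apply \eqref{eq:distance} with $i=b',2b',\dots,2nb'$, using the first line if $e'>2nb'$ and the second otherwise. This gives $2n$ elements of $G(F_\fq)$. Of two given edges at $o$, one is avoided by at least $n$ of the corresponding segments. We obtain $\tau_1,\dots,\tau_n\in\Gal(A_K/kK)$ and $g_1,\dots,g_n\in G(F_\fq)$ with
\[
\tau_ix=[z,g_i],\qquad\sigma\tau_ix=[z,g_is],\qquad\|g_i\|\le8nb',
\]
such that the $g_i\Omega_1$ are linearly disjoint. Lemma \ref{lem:independent} at $\fp$ shows that $\Omega$ and $s\Omega$ are linearly disjoint subfields of $\Omega_1$. Therefore the $2n$ fields $g_i\Omega$, $g_is\Omega$ are linearly disjoint over $\M$.

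\medskip
\textit{Step 2: an auxiliary curve.} The $2n$ maps $p_{g_i},p_{g_is}$ to $X$ are all defined on a curve $X^*=X(\fm^*)$, with $\fm^*$ of norm at most $C^n$. They are rational over $k^*=kF_{\fm^*}$, and $[k^*:k]\le C^n$. Being local isometries, they all have the same degree, which is at most $C^n$. Form the fiber product
\[
V=X^*\times_{X^{2n}}Y^{2n}.
\]
It is finite and flat over $X^*$, and geometrically integral by step 1. It carries the $A_K$-rational point
\[
w=\big([z,1],(\tau_iy,\sigma\tau_iy)_i\big).
\]
By \eqref{eq:orbit}, $w$ has at least $C^{-n}D^{1/3}$ conjugates over $k^*K$, and all of them lie on $V$.

Let $u_i,v_i$ be the functions $\xi,\theta$ on the factor $Y$ belonging to $g_i$. Let $u_i',v_i'$ be those on the factor belonging to $g_is$. Put
\[
L=\Qb(u_i,u_i',v_i:1\le i\le n),\qquad\Delta=[L:\Qb(u_1)]\le C^n .
\]
In the function field $L$, each $u_i$ and $u_i'$ has degree $\Delta$, and each $v_i$ and $\delta(u_i)^{-1}$ has degree at most $C\Delta$. Counting poles, we see that for $t\geq1$
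\begin{equation}\label{eq:dimension}
\begin{gathered}
\text{the polynomials of degree $\le t$ in the $u_i,u_i',v_i,\delta(u_i)^{-1}$}\\
\text{span a subspace of $L$ of dimension at most $Cnt\Delta$.}
\end{gathered}
\end{equation}

The field $L$ has a basis over $\Qb(u_1)$ consisting of monomials of degree less than $\Delta$ in the $u_i,u_i',v_i$. This is because the span of the monomials of degree $\le t$ grows strictly with $t$ until it is $L$. Multiply these monomials by $1,u_1,\dots,u_1^{\Delta-1}$, and by the $2^n$ squarefree monomials in the $v_i'$. The latter are linearly independent over $L$, since $v_i'\in g_is\Omega\setminus\M$. We get
\[
R=2^n\Delta^2
\]
monomials $\mu_1,\dots,\mu_R$ of degree at most $2\Delta+n$, linearly independent over $\Qb$ as functions on $V$.

A nonzero linear combination of them has at most $C^n$ zeros. Fix $\lambda$ so small that $w$ has more conjugates than this. Then there are conjugates $w_1,\dots,w_R$ of $w$ over $k^*K$ such that
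\[
\Theta=\det\big(\mu_a(w_c)\big)_{a,c}\ne0 .
\]
All entries are finite, since for large $D$ no conjugate of $x$ is a pole of $\xi$.

\medskip
\textit{Step 3: the determinant is small above $\fp'$.} Work in a finite subextension $k'$ of $A_K/kK$ containing all the coordinates. At a place $\fP$ of $k'$, let $|w_c|_\fP$ be the maximum of $1$ and the absolute values of the $4n$ coordinates $u_i,u_i',v_i,v_i'$ at $w_c$.

For $\fP$ above $\fp'$, call the column $c$ \textit{good} if, for all $i$, $u_i(w_c)$ is $\fP$-integral and $\delta(u_i(w_c))$ is a $\fP$-unit. The condition for a given $i$ can fail only when a certain conjugate of $x$ reduces into a fixed finite set. By \textbf{S2}, at most $I_\fp(x)$ conjugates have any given reduction. By \eqref{eq:orbit} and the choice of $\fp$, the proportion of conjugates that reduce into this set is at most $CD^{-1/3}$. The Galois group permutes the places above $\fp'$ transitively. So, on average over these places, at most $CnD^{-1/3}R\le R/4$ columns are not good.

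Since $\Gal(A_K/kK)$ is abelian, we have $u_i'(w_c)=\sigma u_i(w_c)$ and $v_i'(w_c)=\sigma v_i(w_c)$. By \eqref{eq:congruence}, lemma \ref{lem:hensel} applies in every good column. Replace each $v_i'$ in $\mu_a$ by $\Phi_m(u_i,u_i',v_i,\delta(u_i)^{-1})$, and call the result $\tilde\mu_a$. In a good column, $\mu_a(w_c)$ and $\tilde\mu_a(w_c)$ are integral and their difference has valuation at least $m\epsilon$.

The $\tilde\mu_a$ have degree at most $2\Delta+Cnm$. By \eqref{eq:dimension} they span a space of dimension at most $Cn\Delta(\Delta+nm)$. For $n$ large this is at most $R/4$, if we take
\begin{equation}\label{eq:m}
m=\lfloor2^n\Delta/(C_1n^2)\rfloor
\end{equation}
with a sufficiently large constant $C_1$.

Write each good column as the column of values of the $\tilde\mu_a$ plus an error, and expand $\Theta$ by multilinearity. A term with more than $R/4$ columns of the first kind vanishes. If $r_\fP$ is the number of good columns, we conclude that
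\[
|\Theta|_\fP\le|p|_\fP^{\,m\epsilon(r_\fP-R/4)}\prod_c|w_c|_\fP^{2\Delta+n}.
\]
The average of $r_\fP-R/4$ is at least $R/2$.

\medskip
\textit{Step 4: the product formula.} At the other finite places the same bound holds without the power of $|p|_\fP$. At the infinite places it holds with $R!$ in place of that power. Each coordinate of $w_c$ has height at most $C(1+h(\xi(x)))$. The product formula for $\Theta$ therefore gives
\[
\frac{\epsilon\log p}{2[kK:\Q]}\,mR\le R\log R+CR\,(2\Delta+n)\,n\,\big(1+h(\xi(x))\big).
\]
Since $\log R\le Cn$, this and \eqref{eq:m} yield
\[
2^n\le Cn^4\big(1+h(\xi(x))\big).
\]
As $n=\lfloor\lambda\log D\rfloor$, this contradicts \textbf{S4} for large $D$.
\end{proof}

\section{Supersingular Primes}

We keep the standard cover. At a prime that does not split in $K$, the place of the height argument is taken by equidistribution.

\begin{lemma}\label{lem:onto}
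Let $\fP$ be a place of $\Qb$ above a usable prime $\fp$. For all but finitely many $K$ in which $\fp$ does not split, and every CM point $x\in X$ with field $K$, each supersingular point of $X$ modulo $\fP$ is the reduction of a conjugate of $x$ over $kK$.
\end{lemma}

\begin{proof}
We use the adelic form of Duke's theorem \cite[Thm.~4.6]{ELMV}. It says that for a sequence of adelic torus orbits in the automorphic quotient of $B'^\times/F^\times$, with discriminants tending to infinity, every weak limit of the orbit measures is a probability measure invariant under the adelic points of $\SL_1(B')$. It applies to the orbits in \textbf{S3} for any sequence of distinct fields $K$.

Project to the finite set $B'^\times\backslash B_f'^\times/U'F_f^\times$. The reduced norm maps this set to a finite abelian group, and the supersingular points of $X$ map into a single fiber. The norm is a homomorphism on $K_f^\times$, so each orbit gives this fiber a mass at least the reciprocal of the order of that group. The invariance of a limit measure, together with the Hasse--Schilling norm theorem, shows that every point of the fiber has positive limit mass.

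Thus, with finitely many exceptions for $K$, a given supersingular point of $X$ is the reduction of some $t\cdot x$, up to the action of $F_f^\times$. The central factor can be absorbed in $t$. Then $t\cdot x$ lies on $X$, so $t$ acts trivially on $F_\fm$. If $K\not\subset k$, we have $kK\cap K^\ab=KF_\fm$ by \eqref{eq:standard}, and $t$ is induced by an element of $\Gal(\Qb/kK)$.
\end{proof}

We next need primes at which the cover behaves in two different ways above the supersingular locus. Theorem \ref{thm:split} supplies them.

\begin{lemma}\label{lem:obstruct}
Let $Y=Z/N'$ with $N'\ne N$. There is a set of usable primes $\fp$ of positive density with the following property. For some place $\fP$ above $\fp$, there are supersingular points $s_1,s_2$ of $X$ over which $Y$ is \'etale, such that every point of $Y$ above $s_1$ is rational over $\F_{p^2}$ and no point above $s_2$ is.
\end{lemma}

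\begin{proof}
Let $n$ exceed the number of subgroups of $N\times N$. Choose a usable prime $\fr$ that is free for $\Omega$, and let $g=\mathrm{diag}(r^b,r^{-b})$ with $b$ as in lemma \ref{lem:independent}. The compositum of $g\Omega,\dots,g^{2n}\Omega$ has group $N^{2n}$. It comes from a standard cover $Z^*\to X^*$ over a field $k^*\supset k$, where $Z^*$ is the normalized fiber product of the pullbacks of $Z$ by the $p_{g^i}$. Choose an adapted triple for this cover, with residue characteristics different from $r$.

By weak approximation there are infinitely many nonisomorphic CM fields $K\subset B$ that split at this triple and for which $\kappa^{-1}K_\fr\kappa$ is diagonal for some $\kappa\in\SL_2(\Z_r)$. Let $z\in\fh$ be the fixed point of $K^\times$. By theorem \ref{thm:split} we can choose $K\not\subset k$ so that the fiber of $Z^*$ at $[z,\kappa]$ has the full group $N^{2n}$, and none of the points $[z,\kappa g^i]\in X$ is a branch point.

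Let $x=[z,\kappa]\in X$. As in step 1 above, there is $\tau\in\Gal(\Qb/kK)$ with $\tau^ix=[z,\kappa g^i]$ for all $i$. The fibers of $Z$ at these $2n$ points generate an extension of degree $|N|^{2n}$ of $k^*K^\ab$. Hence the fields $A_{\tau^ix}$, $1\le i\le2n$, are linearly disjoint over $A_K$, each with group $N$.

Put $x_1=\tau x$, $x_2=\tau^2x$ and $E=A_{x_1}A_{x_2}$. Choose $\psi_0\in\Gal(\Qb/k)$ nontrivial on $K$; it preserves $A_K$. The $n$ fields $\psi_0\tau^{2i}E$, $0\le i<n$, are linearly disjoint over $A_K$, and $E/A_K$ has fewer than $n$ subextensions. So for one of the elements $\psi=\psi_0\tau^{2i}$ we have
\[
E\cap\psi E=A_K .
\]
On $K^\ab$, the element $\psi^2$ is the transfer of $\psi$. It is therefore given by an idele of $F$ that acts trivially on $F_\fm$, and so it fixes $x_1$ and $x_2$.

Choose $c_i\in Z$ above $x_i$. By Jordan's theorem there is $\nu\in N$ lying in no conjugate of $N'$. For $h\in\Gal(\Qb/\psi E)$ we have
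\[
(h\psi)^2c_i=h\psi^2c_i .
\]
These $h$ induce all of $\Gal(E/A_K)=N\times N$. We can thus arrange that $(h\psi)^2c_1=c_1$ and $(h\psi)^2c_2=\nu c_2$.

By Chebotarev's theorem, a set of primes $\fp$ of positive density have a place $\fP$ whose Frobenius agrees with $h\psi$ on a finite Galois extension of $k$ containing $K$ and the two fibers. These primes are inert in $K$, so the reductions $s_i$ of the $x_i$ are supersingular. For all but finitely many of them, the cover is \'etale over $s_1$ and $s_2$. If $\fp$ is usable, the $p^2$th power map acts on the two fibers of $Z$ through $1$ and $\nu$. This gives the assertion for $Y$.
\end{proof}

The two cases can now be put together.

\begin{thm}\label{thm:main}
For every standard cover, $N_x=N$ for all but finitely many CM points $x$.

Consequently, let $Y$ be a geometrically irreducible curve over a number field $k\supset F$, and let $\pi:Y\to X_U$ be a nonconstant $k$-morphism. For all but finitely many $y\in Y(\Qb)$ such that $\pi(y)$ is a CM point, we have
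\[
[kK^\ab(y):kK^\ab]\ge d(\pi),
\]
where $K$ is the field of $\pi(y)$. In particular, if infinitely many such $y$ are rational over $kK^\ab$, then $Y$ is a congruence cover. If $\pi$ has no nontrivial congruence subcover, then its fiber is irreducible over $kK^\ab$ at all but finitely many CM points in its image.
\end{thm}

\begin{proof}
Fix a standard cover and a proper subgroup $N'$. We must show that only finitely many CM points $x$ lift to a point $y\in(Z/N')(A_K)$. Choose an adapted triple inside the set of lemma \ref{lem:obstruct}. Theorem \ref{thm:split} deals with the points whose field splits at all three primes.

Suppose that one of them, $\fp$, does not split in $K$, and that $K$ is not among the exceptions of lemma \ref{lem:onto}. Let $\fP,s_1,s_2$ be as in lemma \ref{lem:obstruct}. There are $\gamma_1,\gamma_2\in\Gal(\Qb/kK)$ such that $\gamma_ix$ reduces to $s_i$. The completion of $kK$ at $\fP$ is the quadratic extension $K_\fp$ of $\Q_p$. Choose $\phi$ in the decomposition group at $\fP$ that induces the Artin symbol of $p\in K_\fp^\times$. Then $\phi$ acts on the residue field as the $p^2$th power map. It fixes all the conjugates of $x$ over $kK$, because $F_\fp^\times$ acts trivially.

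The points $\gamma_1y$ and $\phi\gamma_1y$ lie above $\gamma_1x$ and have the same reduction. The cover is \'etale there, so they are equal. Since $A_K/kK$ is abelian, $\phi$ then fixes $\gamma_2y$ as well. The reduction of $\gamma_2y$ is thus an $\F_{p^2}$-rational point above $s_2$, a contradiction.

Only finitely many fields $K$ remain. For each of them, choose a new adapted triple among the primes that split in $K$, and apply theorem \ref{thm:split} again. This proves the first assertion.

For the second we may enlarge $k$, and assume that $\Qb(Y)\subset\Qb(Z)$ for a standard cover, with the map $f$ from $Z$ to $Y$ defined over $k$. There are exactly $d(\pi)$ distinct maps among the $f\circ\nu$, $\nu\in N$, and any two of them agree at only finitely many points. Let $c\in Z$ lie above $y$, with image $x\in X$. If $N_x=N$, all the $f(\nu c)$ are conjugate to $y$ over $A_K$. With finitely many exceptions there are $d(\pi)$ of them.
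\end{proof}

\section{Two Applications}

When $J$ is a quotient of the Jacobian, the points $\varphi(x)$ in the next statement are Heegner points.

\begin{cor}\label{cor:heegner}
Let $X$ be a geometric component of $X_U$, and let $\varphi:X\to J$ be a nonconstant morphism to an abelian variety, all defined over a number field $k\supset F$. For every prime $\ell$ outside a finite set, only finitely many CM points $x\in X$ satisfy $\varphi(x)\in\ell J(kK^\ab)$.
\end{cor}

\begin{proof}
The image of $\pi_1(X(\mathbb{C}))$ in $H_1(J(\mathbb{C}),\Z)$ is nonzero. So for almost all $\ell$, each component of the pullback of $\ell:J\to J$ is an abelian cover of $X$ of degree divisible by $\ell$. The group $\Gal(\M/\Qb(X))$ has finite abelianization, since every compact open subgroup of $G_f$ does. Hence for large $\ell$ these components are not congruence covers. Enlarge $k$ so that they are defined over it, and apply theorem \ref{thm:main}.
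\end{proof}

The theorem passes to $\ell$-adic towers by the Frattini argument of Serre \cite[\S10.6]{Se}.

\begin{cor}\label{cor:ZP}
Let $\pi:Y\to X_U$ be as in theorem \ref{thm:main}, with $Y$ smooth. Let $\mathcal J\to Y$ be a principally polarized abelian scheme of relative dimension $g\ge2$, whose geometric $\ell$-adic monodromy group is open in $\Sp_{2g}(\Z_\ell)$. Then for all but finitely many $y$ such that $\pi(y)$ is a CM point, the $\ell$-adic Galois image of $\mathcal J_y$ is open in $\mathrm{GSp}_{2g}(\Z_\ell)$.
\end{cor}

\begin{proof}
Let $\Pi$ be the image of $\Gal(\overline\M/\M\cdot\Qb(Y))$. It is normal in the geometric monodromy group. The Lie algebra of the quotient is a quotient of that of $G(F\otimes\Q_\ell)$, whose simple factors have type $A_1$. Since $\mathfrak{sp}_{2g}$ is simple of another type, $\Pi$ is open. Its Frattini subgroup is then open, and contains a principal congruence subgroup $\Pi_0$ of $\Sp_{2g}(\Z_\ell)$.

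Take a standard cover that dominates the cover of $Y$ of level $\Pi_0$, enlarging $k$ accordingly. The image $H_y$ of $\Gal(\Qb/A_K(y))$ lies in $\Sp_{2g}(\Z_\ell)$, because $A_K$ contains all roots of unity. By theorem \ref{thm:main}, $H_y\Pi_0\supset\Pi$ for all but finitely many $y$. Then $(H_y\cap\Pi)\Pi_0=\Pi$, and so $H_y\supset\Pi$. The multiplier is the cyclotomic character, which has open image.
\end{proof}

Such a $\mathcal J_y$ has Mumford--Tate group $\mathrm{GSp}_{2g}$. The image of $Y$ in $X_U\times\mathcal A_g$ therefore has finite intersection with the union of all subvarieties $\{x\}\times S$, where $x$ is a CM point and $S\subsetneq\mathcal A_g$ is special. This is what the Zilber--Pink conjecture predicts for these subvarieties, and no degeneration of $\mathcal J$ is required.

\end{document}
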